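\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{note}{Remark}
\newtheorem{ex}{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bpf}{\par\noindent\emph{Proof: }}
\newcommand{\epf}{\hfill$\Box$\par\medskip}

\title{Optimal Rates for the Distributed Computation of Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dependent memoryless sources $X_1,\ldots,X_m$ over $\F_q$ are encoded separately, and a receiver must recover a subspace $W$ of their linear combinations. Lalitha, Prakash, Vinodh, Kumar and Pradhan gave a closed-form sum rate for this problem, achieved by nested linear codes. We replace nested codes by arbitrary arrangements of linear codes. For every distribution, we determine the exact rate region of linear encoders with a receiver of the K\"orner--Marton type. This region contains the nested-code rates and can lower the sum rate by a factor of order $m$. If the distribution is symmetric with respect to $W$, it is the rate region of linear encoders with any receiver. If in addition $q=2$ and $\dim W=2$, it meets the cut-set bound.

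We then show that the optimal sum rate has no closed form in general. For a class of symmetric binary sources we determine it among all codes, using the polynomial Freiman--Ruzsa theorem to show that linear encoders are optimal. For one fixed $m$ and $W$, the answer has infinitely many corners as one source probability varies, so no single-letter or finite-letter formula gives it. Whether a given sum rate is achievable is undecidable. Both statements hold for linear and for arbitrary encoders.
\end{abstract}

\section{Introduction}

K\"orner and Marton \cite{KM} showed that a receiver can learn the modulo-two sum of two binary sources without learning the sources. The two encoders apply one parity-check matrix, and the receiver adds the syndromes. For doubly symmetric sources this is optimal, and it improves on Slepian--Wolf (SW) coding \cite{SW}. Lalitha \emph{et al.} \cite{L} extended the method to $m$ sources and a subspace of linear combinations. Their best scheme uses nested codes. Its sum rate is an explicit function of the entropies of subspaces, and they proved it optimal in certain examples.

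This paper concerns the optimal rate. We enlarge the achievable region, prove a matching converse for all symmetric sources, and show that no formula of the kind given in \cite{L} can be optimal in general.

\subsection{System Model}

The model is that of \cite{L}. The sources are i.i.d.\ in time, with joint distribution $P$ on $\F_q^m$, and are linearly independent as random variables. Their linear combinations form a space $V\cong\F_q^m$. The receiver wants the subspace $W$ spanned by the entries of
\[
[Z_1,\ldots,Z_s]=[X_1,\ldots,X_m]\Gamma ,
\]
where $\Gamma$ has rank $s$. Bold letters denote blocks of length $n$. Logarithms are binary, and $h$ is the binary entropy function.

\emph{Encoders and achievability}: Encoder $i$ maps $\bX_i$ to a message. It is \emph{linear} if the message is $A_i\bX_i$ for a matrix $A_i$ over $\F_q$. A rate tuple $(R_1,\ldots,R_m)$ is achievable if, for every $\delta>0$, there are codes of rates at most $R_i+\delta$ whose block error probability tends to zero. We write $R^*_{\rm lin}$ and $R^*$ for the least achievable sum rates with linear and with arbitrary encoders.

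\emph{Symmetric sources}: We call $P$ \emph{$W$-symmetric} if $P(x)$ depends only on $x\Gamma$. For $m=q=2$ and $W=\langle X_1+X_2\rangle$, these are the doubly symmetric sources of \cite{KM}.

\emph{The nested-code rate}: Let $\cH(U)$ be the joint entropy of the variables in a subspace $U$. For $U'\subsetneq U$ put
\[
\cH(U|U')=\cH(U)-\cH(U'),\qquad \cH_N(U|U')=\frac{\cH(U|U')}{\dim U-\dim U'} .
\]
The common code (CC) approach of \cite{L} has rate $R_{\rm CC}(W)=\max_{U'\subsetneq W}\cH_N(W|U')$ per encoder. The selected subspace (SS) approach has rate $R_{\rm SS}(W)=\min_{U\supseteq W}R_{\rm CC}(U)$. The distribution determines a chain $0=W^{(0)}\subsetneq\cdots\subsetneq W^{(r)}=V$. If $W^{(j)}$ is its first member containing $W$, then $R_{\rm SS}(W)=\cH_N(W^{(j)}|W^{(j-1)})$ \cite[Thm.~5]{L}, and the nested codes (NC) approach has sum rate
\begin{equation}\label{eq:NC}
R_{\rm NC}(W)=\cH(W^{(j-1)})+(m-\dim W^{(j-1)})\,\cH_N(W^{(j)}|W^{(j-1)}).
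\end{equation}
This is at most $mR_{\rm SS}(W)$ and at most $\cH(V)$ \cite[Thms.~9, 10]{L}.

\subsection{Our Work}

\emph{A larger region, with a converse}: In the CC, SS and NC approaches, the receiver first combines the received symbols so that only a subspace $U\supseteq W$ remains, and then decodes $U$. Theorem~\ref{thm:region} gives, for every $P$, all rates that linear encoders can achieve with such a receiver. For $W$-symmetric sources no other receiver does better. The region has a closed form in two cases. For two binary combinations it is optimal among all codes (Corollary~\ref{cor:two}). For a hyperplane containing no $X_i$, it shows that \eqref{eq:NC} is optimal among linear encoders (Corollary~\ref{cor:hyp}).

\begin{ex}\label{ex:gap}
Let $q=2$, $m\ge4$, $Z_1=X_1+X_2$ and $Z_2=X_1+\cdots+X_m$. Let $P$ be $W$-symmetric, with independent $Z_k\sim\text{Bernoulli}(p_k)$ and $0<p_2<p_1<\frac12$. By \cite[Lemma~4]{L} the chain is $0\subsetneq\langle Z_2\rangle\subsetneq W\subsetneq V$. Then \eqref{eq:NC} and Corollary~\ref{cor:two} give
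\[
R_{\rm NC}(W)=(m-1)h(p_1)+h(p_2),\qquad R^*=R^*_{\rm lin}=2h(p_1)+(m-2)h(p_2).
\]
The ratio tends to $(m-1)/2$ as $p_2\to0$. No larger order is possible, since always $R_{\rm NC}(W)\le m\cH(W)\le mR^*$.
\end{ex}

\emph{No general formula}: The natural goal is a single-letter expression, in place of \eqref{eq:NC}, that is optimal for all $P$ and $W$. We show that none exists. Theorem~\ref{thm:program} determines $R^*$ and $R^*_{\rm lin}$ for a class of binary sources that can express optimization problems over matrices. One such problem yields a sum rate with infinitely many corners, which excludes every finite-letter formula (Theorem~\ref{thm:noformula}). Another shows that achievability is undecidable (Theorem~\ref{thm:undec}). These sources are symmetric, have full support, and are invertible linear transforms of independent bits, like the sources in the optimality examples of \cite{L}.

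\emph{What is not proved}: For asymmetric $P$, other receivers can do better than those of Theorem~\ref{thm:region}. Theorems~\ref{thm:noformula} and \ref{thm:undec} use many sources, so they do not settle the two-source problem. We also do not show that $R^*$ is hard to approximate.

\subsection{Other Related Work}

For the sum of two binary sources, Ahlswede and Han \cite{AH} combined linear and unstructured codes, and Nair and Wang \cite{NW} gave outer bounds. Tsujino and Watanabe \cite{TW}, building on work of Kakishima and Watanabe, found exactly when the SW rate can be beaten. Their multi-letter scheme can improve on both the SW and the K\"orner--Marton sum rates, which are all that Theorem~\ref{thm:region} offers in that case.

Nested codes for function computation are studied in \cite{KP,Lim,Pas}. Linear codes with prescribed overlaps, which are close to the layered codes of Corollary~\ref{cor:layer}, were used for multiple descriptions in \cite{SP}. Sun \cite{Sun1,Sun2} studied users who observe linear functions of uniform data. In \cite{Sun1} a sumset inequality gives a converse for nonlinear codes. In \cite{Sun2} the capacity has infinitely many linear pieces as the dimensions of the observations vary. In Theorem~\ref{thm:noformula}, by contrast, the alphabets and $W$ are fixed.

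The linear algebra behind our negative results has close precedents. Mat\'u\v{s} \cite{Mat} proved that the almost entropic cone is not polyhedral. Sun \cite{Sun3} proved that the cone of rank functions of $20$ or more subspaces is not polyhedral, or even semialgebraic. Lemma~\ref{lem:tri} exhibits the same phenomenon in the form we need. K\"uhne and Yashfe \cite{KY} proved that approximate representability of matroids by subspaces is undecidable, and Yashfe \cite{Y} proved the analogue for entropies. We borrow from \cite{KY} the use of von Staudt constructions together with a solvable group whose word problem is undecidable. Our contribution here is Theorem~\ref{thm:program}, which carries such phenomena into the sum rate of a one-hop problem with one receiver, for all codes. Its converse rests on the theorem of Gowers, Green, Manners and Tao \cite{GGMT}.

K\"orner \cite{Kor} raised the general question of when single-letter characterizations exist. Agarwal \cite{Ag} excluded certain finite-letter formulas for channels with memory. Li \cite{Li} gave characterizations in a broader first-order language, whose auxiliary variables have no cardinality bounds. Our results do not exclude those.

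Section~\ref{sec:profile} defines rank profiles, and Section~\ref{sec:region} gives the rate region. Section~\ref{sec:program} constructs the binary sources, and Section~\ref{sec:no} proves the negative results. The longer proofs are in the appendices.

\section{Rank Profiles}\label{sec:profile}

An \emph{arrangement} is a tuple of subspaces $L_1,\ldots,L_m$ of some $\F_q^\ell$. Put $L=\bigoplus_i X_i\otimes L_i\subseteq V\otimes\F_q^\ell$. The \emph{rank profile} of the arrangement is the function
\[
\lambda_L(U)=\dim\big(L\cap(U\otimes\F_q^\ell)\big),\qquad U\subseteq V .
\]
Let $\Lambda$ be the closure of the set of nonnegative multiples of rank profiles. Profiles add under direct sums of arrangements, so $\Lambda$ is a convex cone. It depends only on $m$ and $q$. Every $\lambda\in\Lambda$ satisfies $0\le\lambda(U)\le\lambda(V)=\sum_i\lambda(\langle X_i\rangle)$.

The row spaces of linear encoders $A_1,\ldots,A_m$ form an arrangement with $\ell=n$. In that case $L$ is the space of linear forms in the source symbols whose values the receiver knows. We call a receiver \emph{direct for $U$} if it estimates the block of $U$ from the values of the forms in $L\cap(U\otimes\F_q^n)$ alone.

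\section{Rate Region of Linear Encoders}\label{sec:region}

\subsection{The General Region}

For $U\subseteq V$, let $\cR_U$ be the set of rate tuples for which some $\lambda\in\Lambda$ satisfies
\begin{equation}\label{eq:region}
R_i\ge\lambda(\langle X_i\rangle)\ \ \text{for all } i,\qquad
\lambda(U)-\lambda(U')\ge\cH(U|U')\ \ \text{for all } U'\subsetneq U .
\end{equation}

\begin{thm}[Rate region]\label{thm:region}
\begin{enumerate}
\item For every $P$ and $U$, the rate tuples achievable by linear encoders with a receiver that is direct for $U$ are exactly those in $\cR_U$. In particular, $W$ can be computed at every rate tuple in $\bigcup_{U\supseteq W}\cR_U$.
\item If $P$ is $W$-symmetric, then $\cR_W$ is the rate region for computing $W$ with linear encoders and an arbitrary receiver.
\end{enumerate}
\end{thm}
\bpf See Appendix~\ref{app:region}. \epf

The CC and SS receivers are direct. The NC receiver is direct for $W^{(j)}$, because each of its stages uses only earlier estimates and encoded elements of $W^{(j)}$. So the first part of Theorem~\ref{thm:region} contains all three approaches. The following subregion is given by finitely many linear inequalities. Write $V_S=\langle X_i:i\in S\rangle$.

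\begin{cor}[Layered codes]\label{cor:layer}
Let $U\supseteq W$. Suppose that numbers $r_S\ge0$, $S\subseteq\{1,\ldots,m\}$, satisfy
\[
\sum_S r_S\big[\dim(U\cap V_S)-\dim(U'\cap V_S)\big]\ge\cH(U|U')\quad\text{for all }U'\subsetneq U .
\]
Then linear encoders compute $W$ at the rates $R_i=\sum_{S\ni i}r_S$.
\end{cor}
\bpf Take $\ell=1$, with $L_i=\F_q$ for $i\in S$ and $L_i=0$ otherwise. This arrangement has profile $U\mapsto\dim(U\cap V_S)$. Use the combination of these profiles with coefficients $r_S$ in \eqref{eq:region}. \epf

\subsection{Two Classes with a Closed-Form Solution}

Let $\Gamma_i$ be the $i$th row of $\Gamma$. Let $W_i$ consist of the elements of $W$ that do not involve $X_i$.

\begin{cor}\label{cor:two}
Let $q=2$ and $s=2$, and let $P$ be $W$-symmetric. With arbitrary encoders, and also with linear encoders, the rate region is the set of nonnegative tuples such that
\[
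R_i\ge\cH(W|W_i)\ \text{ if }\Gamma_i\ne0,\qquad R_i+R_k\ge\cH(W)\ \text{ if }\Gamma_i,\Gamma_k\text{ are distinct and nonzero}.
\]
\end{cor}
\bpf Give the receiver all sources except $X_i$, or all except $X_i$ and $X_k$. By symmetry, the remaining entropy of $W$ is $\cH(W|W_i)$ or $\cH(W)$, respectively. This proves the converse.

For achievability, sort the sources with $\Gamma_i\neq0$ into classes $C_1,C_2,C_3$ according to the value of $\Gamma_i$. At most one class is empty. The nonzero elements of $W$ are $w_1,w_2,w_3$, where $w_j$ is the sum of the sources in the two classes other than $C_j$. Let $\rho_j$ be the least rate in $C_j$, with $\rho_j=\infty$ if $C_j$ is empty, and number the classes so that $\rho_1\ge\rho_2\ge\rho_3$. Replace $\rho_1$ by $\min(\rho_1,\rho_2+\rho_3)$. We then have $\rho_2+\rho_3\ge\cH(W)$ and $\rho_j\ge\cH(W|\langle w_j\rangle)$ for all $j$.

Apply Corollary~\ref{cor:layer} with $U=W$ and
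\[
r_{C_1\cup C_2\cup C_3}=\rho_2+\rho_3-\rho_1,\qquad r_{C_1\cup C_3}=\rho_1-\rho_2,\qquad r_{C_1\cup C_2}=\rho_1-\rho_3 .
\]
The three spaces $W\cap V_S$ are $W$, $\langle w_2\rangle$ and $\langle w_3\rangle$. Each source in $C_j$ has rate $\rho_j$. The left side of the condition is $\rho_2+\rho_3$ for $U'=0$, and $\rho_j$ for $U'=\langle w_j\rangle$. \epf

In Example~\ref{ex:gap}, add the bounds on $R_1+R_3$, on $R_2+R_4$, and on $R_i$ for $i\ge5$. This gives the stated sum rate, and $R_1=R_2=h(p_1)$, $R_3=\cdots=R_m=h(p_2)$ attains it.

\begin{cor}\label{cor:hyp}
Let $s=m-1$, suppose that no $X_i$ lies in $W$, and let $P$ be $W$-symmetric. Then
\[
R^*_{\rm lin}=R_{\rm NC}(W)=\cH(W)+R_{\rm CC}(W).
\]
\end{cor}
\bpf For an arrangement, put $L_\Sigma=\sum_iL_i$. The image of $L$ in $(V/W)\otimes\F_q^\ell$ is a copy of $L_\Sigma$, so $\lambda_L(V)-\lambda_L(W)=\dim L_\Sigma$. Since $L\subseteq V\otimes L_\Sigma$, we also have $\lambda_L(W)-\lambda_L(U')\le\dim(W/U')\dim L_\Sigma$. Hence \eqref{eq:region} with $U=W$ forces $\lambda(V)-\lambda(W)\ge R_{\rm CC}(W)$ and $\lambda(W)\ge\cH(W)$. Theorem~\ref{thm:region} now gives $R^*_{\rm lin}\ge\cH(W)+R_{\rm CC}(W)$.

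By symmetry, $\cH(V|W)=\log q$. If $R_{\rm CC}(W)=\log q$, the lower bound is $\cH(V)$, which is at least $R_{\rm NC}(W)$. Otherwise $R_{\rm SS}(W)<\log q\le R_{\rm SS}(V)$. The first member $W^{(j)}$ of the chain containing $W$ is then not $V$, so it is $W$. Now \eqref{eq:NC} equals $\cH(W)+\cH_N(W|W^{(j-1)})$, which is at most $\cH(W)+R_{\rm CC}(W)$. \epf

\section{A Class of Sources for Which Linear Encoders Are Optimal}\label{sec:program}

From now on $q=2$. A \emph{subspace program} consists of a finite set $\cN$ of nodes, a set $\cE$ of arcs $(b,b')$ between distinct nodes, a partition $\cG$ of $\cN$ into groups, and integer weights $c_b$, $b\in\cN$. Each group $\beta$ is assigned a capacity $\kappa_\beta\in(0,1)$. A \emph{solution of length $n$} is a family of subspaces $S_b\subseteq\F_2^n$ such that
\begin{enumerate}
\item $S_b\subseteq S_{b'}$ for every arc $(b,b')$, and
\item for each group $\beta$, the sum $\sum_{b\in\beta}S_b$ is direct and has dimension at most $\kappa_\beta n$.
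\end{enumerate}
The \emph{value} $v$ is the supremum of $\frac1n\sum_bc_b\dim S_b$ over all lengths and solutions. We assume that each group contains a \emph{slack node}, which has weight zero and meets no arc. Adding such nodes does not change $v$.

We associate sources with the program as follows. Let $g_b$, $b\in\cN$, be the unit vectors of $\F_2^{\cN}$, and put $g_e=g_b+g_{b'}$ for an arc $e=(b,b')$. Let $\cB$ consist of $\cN$ and the sets $(\cN\setminus\{b\})\cup\{e\}$, one for each arc $e=(b,b')$. For each $I\in\cB$, the vectors $g_j$, $j\in I$, form a basis. For $j\in\cN\cup\cE$, let $w_j\ge1$ be the number of members of $\cB$ that contain $j$. Put $c_e=0$ for arcs. Given an integer $\mu\ge2+\max_b|c_b|$, set $\mu_j=\mu w_j+c_j\ge2$.

The sources are independent uniform bits $X_{j,i}$, for $j\in\cN\cup\cE$ and $1\le i\le\mu_j$, together with one bit $T_\beta$ for each group:
\begin{equation}\label{eq:source}
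Y_j=\sum_{i=1}^{\mu_j}X_{j,i},\qquad (Z_b)_{b\in\cN}=\sum_jY_jg_j,\qquad T_\beta=\sum_{b\in\beta}Z_b+\xi_\beta .
\end{equation}
The $\xi_\beta\sim\text{Bernoulli}(p_\beta)$ are independent of each other and of the $X_{j,i}$, with $p_\beta<\frac12$ and $1-h(p_\beta)=\kappa_\beta$. The receiver wants the span $W$ of all the $Z_b$ and $T_\beta$.

There are $m=\sum_j\mu_j+|\cG|$ sources, and $\cH(V)=m-\kappa$, where $\kappa=\sum_\beta\kappa_\beta$. The distribution has full support. It is $W$-symmetric, because it depends only on the variables $\xi_\beta\in W$.

\begin{thm}[Optimal sum rate]\label{thm:program}
From $(\cN,\cE,\cG,c)$ one can compute an integer $\mu$ such that, for every choice of capacities, the sources \eqref{eq:source} have
\[
R^*=R^*_{\rm lin}=m-\mu|\cB|\kappa-v .
\]
\end{thm}
\bpf See Appendix~\ref{app:program}. \epf

The idea of the converse is that a good code must make the basis inequalities indexed by $\cB$ nearly tight. Given the messages, each $\bY_j$ then behaves like a uniform variable on a coset of a subspace, and these subspaces nearly solve the program. The rounding error is linear in the lack of tightness, while the lack of tightness costs $\mu$ times its size in rate.

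\section{Nonexistence of a Formula for the Optimal Sum Rate}\label{sec:no}

Consider variable $d\times d$ matrices over $\F_2$ and a variable subspace $J\subseteq\F_2^d$. A \emph{matrix objective} $\Phi$ is an integer combination of dimensions of subspaces. Each of these subspaces is a sum of some of $\F_2^d$, $J$ and images $\im(f-f')$, where $f$ and $f'$ are $0$, $I$ or products of the matrix variables. For $0<\theta\le\alpha<1$, let $v_\Phi(\alpha,\theta)$ be the supremum of $\Phi/n$ over all $n\ge1$, all $d\le\alpha n/3$, all values of the matrices, and all $J$ with $\dim J\le\theta n$.

\begin{lem}\label{lem:matrix}
From $\Phi$ one can compute a subspace program with a distinguished group. Its value is $v_\Phi(\alpha,\theta)$ whenever that group has capacity $\theta$ and all other groups have capacity $\alpha$.
\end{lem}
\bpf See Appendix~\ref{app:matrix}. \epf

For the rest of this section, $\alpha=1-h(1/4)$.

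\subsection{A Sum Rate with Infinitely Many Corners}

\begin{lem}\label{lem:tri}
For $d\times d$ matrices $x,u$ over $\F_2$, put
\[
a=d-\rank x,\qquad g=d-\dim(\im x+\im ux)+\rank(xux-ux^2).
\]
Then $d\ge ta-\binom t2g$ for every integer $t\ge2$. For every $k\ge1$ there is a pair $x,u$ with $(d,a,g)=\big(\binom{k+1}2,k,1\big)$.
\end{lem}
\bpf See Appendix~\ref{app:tri}. \epf

Define $\gamma$ on $(0,1]$ by
\[
\gamma(\tau)=\frac{t\tau-1}{\binom t2}\quad\text{for }\ \frac2{t+1}\le\tau\le\frac2t,\quad t=2,3,\ldots
\]
This function is continuous. Its slope on the $t$th interval is $2/(t-1)$, so it has a corner at $2/t$ for every $t\ge3$.

Fix $m$, $q$ and $W$. By a \emph{finite-letter formula} we mean a function of $P$ built as follows. It may use a fixed number of copies of the sources and finitely many auxiliary variables on fixed finite alphabets. It may impose polynomial equalities and inequalities on probabilities and entropies, which include Markov conditions. It may apply finitely many suprema, infima, unions, intersections, closures and convex hulls. This covers \eqref{eq:NC} and all single-letter expressions with cardinality bounds.

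\begin{thm}[No finite-letter formula]\label{thm:noformula}
There are fixed $m$ and $W$, real constants $A,A'$, and $W$-symmetric binary distributions $P_p$ of full support, depending affinely on $p\in(\frac14,\frac12)$, such that
\begin{equation}\label{eq:corners}
R^*=R^*_{\rm lin}=A+A'\theta+\frac\alpha3\,\gamma\Big(\frac{3\theta}\alpha\Big)\qquad\text{whenever }\ \theta=1-h(p)\le\frac\alpha3 .
\end{equation}
For this $m$ and $W$, neither $R^*$ nor $R^*_{\rm lin}$ is given by a finite-letter formula.
\end{thm}
\bpf Use the matrix objective $\Phi=2a'-g$, where $a'=\dim(J+\im x)-\dim\im x$ and $g$ is as in Lemma~\ref{lem:tri}. Put $\tau=3\theta/\alpha$, and choose $t\ge2$ with $2/(t+1)\le\tau\le2/t$. We have $a'\le\min(a,\theta n)$ and $d\le\alpha n/3$. The lemma gives
\[
\Phi\le\Big(2-\frac2{t-1}\Big)a'+\frac d{\binom t2}\le\frac{\alpha n}3\big(2\tau-\gamma(\tau)\big).
\]
The pairs with $k=t-1$ and $k=t$ satisfy $d=ta-\binom t2g$, and their ratios $a/d$ are $2/t$ and $2/(t+1)$. Take direct sums of these pairs with $d/n\to\alpha/3$ and $a/n\to\theta$ from below, and let $J$ be a complement of $\im x$. This attains the bound in the limit. Hence $v_\Phi(\alpha,\theta)=\frac\alpha3(2\tau-\gamma(\tau))$.

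Apply Lemma~\ref{lem:matrix} and Theorem~\ref{thm:program}, with noise parameter $p$ in the distinguished group and $1/4$ in the others. Since $\kappa=(|\cG|-1)\alpha+\theta$, we obtain \eqref{eq:corners}.

A finite-letter formula is first-order definable, with real parameters, in $(\mathbb R,+,\cdot,<,\exp)$. By Wilkie's theorem \cite{Wil}, every subset of $\mathbb R$ definable in this structure is a finite union of points and intervals. If the sum rate had such a formula, the set of $p$ with $0<1-h(p)<\alpha/3$ at which it is not differentiable would be definable. By \eqref{eq:corners} this set is countably infinite, a contradiction. \epf

A finite-letter description of the rate region would give one of the sum rate, so it is excluded too. The theorem also shows that the layered codes of Corollary~\ref{cor:layer} do not always exhaust $\cR_W$.

\subsection{Undecidability}

\begin{thm}\label{thm:undec}
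No algorithm decides whether $R^*\le m-\rho\alpha$, given a binary matrix $\Gamma$, a rational $W$-symmetric distribution $P$ of full support, and a rational number $\rho$. The same holds for $R^*_{\rm lin}$.
\end{thm}
\bpf Kharlampovich \cite{Kh} constructed a finitely presented solvable group with undecidable word problem. Present it as a monoid, with a letter for each generator and each inverse, and with finitely many relations $r=1$. Assign a matrix variable to each letter, and let $z$ be one more variable. For a word $w$, put
\[
\sigma=\sum_r\rank(r-I),\qquad \Phi_w=\dim\big(\im(w-I)+\im(zw-z)\big)-\sigma .
\]
Since $\Phi_w\le d$, we have $v_{\Phi_w}(\alpha,\alpha)\le\alpha/3$. We claim that equality holds exactly when $w\ne1$ in the group.

Suppose $w=1$. Then for some $k\ge1$, at most $k$ insertions and deletions of relators turn $w$ into the empty word. Each changes the corresponding matrix by rank at most $\sigma$, so $\rank(w-I)\le k\sigma$. Hence
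\[
\Phi_w\le\min(d,2k\sigma)-\sigma\le\Big(1-\frac1{2k}\Big)d ,
\]
and the value is less than $\alpha/3$.

Suppose $w\ne1$. The group is infinite and solvable, hence amenable, so it has F\o lner sets $F$ of size $d\to\infty$. Each letter acts by left multiplication on all but $o(d)$ points of $F$ without leaving $F$. Extend this action to a permutation of $F$, and use the permutation matrices. Each relator fixes all but $o(d)$ points, so $\sigma=o(d)$. The word $w$ has $o(d)$ fixed points, and therefore at most $d/2+o(d)$ cycles. So $\rank(w-I)\ge d/2-o(d)$. Choose $z$ to map $\im(w-I)$ onto as much of a complement as possible. Then $\Phi_w=d-o(d)$, which proves the claim.

Apply Lemma~\ref{lem:matrix} and Theorem~\ref{thm:program} with every $p_\beta=1/4$, and put $\rho=\mu|\cB||\cG|+\frac13$. The instance is computable from $w$, and $R^*=R^*_{\rm lin}\le m-\rho\alpha$ if and only if $w\ne1$. \epf

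\begin{note}
Replace each source $X_i$ in \eqref{eq:source} by $X_i\Gamma_i$, regarded as an element of $\F_{2^s}$. The receiver then wants the sum of the sources, and $R^*$ is unchanged. So for arbitrary encoders, Theorems~\ref{thm:noformula} and \ref{thm:undec} also apply to computing a single sum over fields of characteristic two.
\end{note}

\appendices

\section{Proof of Theorem \ref{thm:region}}\label{app:region}

\emph{Achievability}: As in \cite[App.~A]{L}, we sort decoding errors by their kernels. Let $\lambda$ satisfy \eqref{eq:region}. The function $U\mapsto\dim U$ is a profile, and adding a small multiple of it to $\lambda$ makes the entropy inequalities strict. So, at an arbitrarily small cost in rate, we may assume that they are strict and that $\lambda=c\lambda_L$ for one arrangement in $\F_q^\ell$.

Put $k=\lceil nc/\log q\rceil$. Draw independent uniform $k\times n$ matrices $B_1,\ldots,B_\ell$, and write $B(a)=\sum_ta_tB_t$ for $a\in\F_q^\ell$. Encoder $i$ sends $B(a)\bX_i$ for each $a$ in a basis of $L_i$. Its rate tends to $\lambda(\langle X_i\rangle)$.

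Regard a block of $U$ as a linear map $\mathbf x:U\to\F_q^n$. It defines a linear map
\[
\phi_{\mathbf x}:U\otimes\F_q^\ell\to\F_q^k,\qquad u\otimes a\mapsto B(a)\mathbf x(u).
\]
From the messages, a direct receiver computes $\phi_{\mathbf x}$ on $L\cap(U\otimes\F_q^\ell)$. It outputs the unique strongly typical block consistent with these values, if there is one.

Suppose that $\mathbf x$ is typical. Let $\mathbf y\ne\mathbf x$ be another typical block, and put $U'=\ker(\mathbf y-\mathbf x)$. Then $\phi_{\mathbf y}-\phi_{\mathbf x}$ induces a uniformly random linear map on $(U/U')\otimes\F_q^\ell$. The image of $L\cap(U\otimes\F_q^\ell)$ in that space has dimension $\lambda_L(U)-\lambda_L(U')$. So $\mathbf y$ is consistent with probability
\[
q^{-k(\lambda_L(U)-\lambda_L(U'))}\le2^{-n(\lambda(U)-\lambda(U'))}.
\]
At most $2^{n(\cH(U|U')+\epsilon)}$ typical blocks agree with $\mathbf x$ on $U'$, where $\epsilon$ can be made arbitrarily small. A union bound over these blocks and the finitely many $U'$ shows that the average error probability tends to zero.

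\emph{Converse}: Let $L$ be the arrangement of row spaces of a code of length $n$. Given the block of $U'$, the input of a direct receiver takes at most $q^{\lambda_L(U)-\lambda_L(U')}$ values. Fano's inequality gives
\[
n\cH(U|U')\le(\lambda_L(U)-\lambda_L(U'))\log q+o(n).
\]
The functions $\frac{\log q}n\lambda_L$ are bounded. A limit point as $n\to\infty$, and then as $\delta\to0$, lies in $\Lambda$ and satisfies \eqref{eq:region}.

\emph{Symmetric sources}: Write $L=\big(L\cap(W\otimes\F_q^n)\big)\oplus L'$. Given the block of $W$, the source block is uniform on an affine space. A basis of $L'$ is linearly independent modulo $W\otimes\F_q^n$. Its values are therefore uniform and independent of the block of $W$. The receiver can replace them by the best fixed values without increasing its error probability, and it is then direct for $W$. \epf

\section{Proof of Theorem \ref{thm:program}}\label{app:program}

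\subsection{Achievability}

Fix $\delta>0$ and a solution of length $n_0$ whose normalized objective is within $\delta$ of $v$. For large $n$, let $n_1$ be the largest multiple of $n_0$ not exceeding $n/(1+\delta)$. Take a direct sum of copies of the solution, of total length $n_1$. Enlarge the slack subspaces until group $\beta$ has total dimension $\lfloor\kappa_\beta n_1\rfloor$. Embed $\F_2^{n_1}$ in $\F_2^n$ by a uniformly random linear injection, and call the resulting subspaces $S_b$. For an arc $e=(b,b')$, put $S_e=S_b$.

Encoder $(j,i)$ sends $\bX_{j,i}$ modulo $S_j$, and each $\bT_\beta$ is sent uncoded. These encoders are linear. The subspace of an arc lies in the subspaces of both its ends, so the receiver obtains each $\bZ_b$ modulo $S_b$. It therefore knows $\boldsymbol\xi_\beta$ modulo $\bigoplus_{b\in\beta}S_b$. This is a uniformly random subspace of dimension at most $\kappa_\beta n/(1+\delta)$. There are $2^{n(1-\kappa_\beta)+o(n)}$ typical noise sequences, so by a union bound the receiver finds $\boldsymbol\xi_\beta$ with probability tending to one. It then knows $\sum_{b\in\beta}\bZ_b$. Since the sum of the $S_b$ is direct, this determines each $\bZ_b$.

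For every $I\in\cB$ we have $\sum_{j\in I}\dim S_j=\sum_b\dim S_b$. The sum rate is therefore
\[
m-\frac1n\sum_j\mu_j\dim S_j=m-\frac{\mu|\cB|}n\sum_b\dim S_b-\frac1n\sum_bc_b\dim S_b .
\]
This tends to $m-\mu|\cB|\kappa-v$ as $n\to\infty$ and $\delta\to0$.

\subsection{An Inequality for Independent Variables}

For independent random variables in $\F_2^n$, the entropic Ruzsa distance is
\[
d[X;Y]=H(X+Y)-\tfrac12H(X)-\tfrac12H(Y).
\]
We use the entropic polynomial Freiman--Ruzsa theorem \cite[Thm.~1.8]{GGMT}: \emph{for any such $X$ and $Y$ there is a subspace $Q\subseteq\F_2^n$ with $d[X;U_Q]+d[Y;U_Q]\le11\,d[X;Y]$, where $U_Q$ is uniform on $Q$.} We also use that independent $A,X,Y$ in an abelian group satisfy
\begin{equation}\label{eq:KV}
0\le H(A+X+Y)-H(A+X)\le H(X+Y)-H(X).
\end{equation}
This is the data-processing inequality $I(Y;A+X+Y)\le I(Y;X+Y)$.

\begin{lem}\label{lem:oneshot}
From $(\cN,\cE,\cG,c)$ one can compute $\mu$ and $C_1$ with the following property. Let the $\bX_{j,i}$ be independent variables in $\F_2^n$ with arbitrary distributions. Define $\bY_j$, $\bZ$ and $\bT$ by \eqref{eq:source}, using independent i.i.d.\ noise, and put $\eta=H(\bZ|\bT)$. Then
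\[
\sum_{j,i}H(\bX_{j,i})-H(\bZ)\le n\big(\mu|\cB|\kappa-\kappa+v\big)+C_1(\eta+1).
\]
\end{lem}
\bpf The constants in $O(\cdot)$ below are computable from $(\cN,\cE,\cG,c)$. They do not depend on $\mu$, on $n$, or on the capacities.

\underline{Step 1: the deficit.} Put
\[
a_j=\frac1{\mu_j}\sum_iH(\bX_{j,i}),\qquad y_j=H(\bY_j),\qquad z=H(\bZ),\qquad z_\beta=H\Big(\sum_{b\in\beta}\bZ_b\Big).
\]
Each $\bT_\beta$ is the output of a separate binary symmetric channel of capacity $\kappa_\beta$. Hence
\begin{equation}\label{eq:cap}
z-\eta=I(\bZ;\bT)\le\sum_\beta\min(z_\beta,n\kappa_\beta)\le n\kappa .
\end{equation}
By \eqref{eq:KV}, $H(\bX_{j,i})\le y_j$. For $I\in\cB$, once the $\bY_j$ with $j\notin I$ are given, $\bZ$ determines the others. So
\[
\sum_{j\in I}a_j\le\sum_{j\in I}y_j\le z\le n\kappa+\eta .
\]
Define the deficit $D=\sum_{I\in\cB}\big(n\kappa+\eta-\sum_{j\in I}a_j\big)$, which is a sum of nonnegative terms. It follows that
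\begin{equation}\label{eq:tight}
0\le y_j-a_j\le D,\qquad n\kappa+\eta-D\le\sum_{b\in\cN}a_b\le z,\qquad |a_e-a_b|\le D\ \text{ for }e=(b,b').
\end{equation}
Together with \eqref{eq:cap}, this gives $z_\beta\ge n\kappa_\beta-D$ for each $\beta$. Since $\mu_j=\mu w_j+c_j$, we also obtain
\begin{equation}\label{eq:obj}
\sum_j\mu_ja_j-z\le\mu|\cB|(n\kappa+\eta)-n\kappa-(\mu-1)D+\sum_bc_ba_b .
\end{equation}

\underline{Step 2: passing to subspaces.} Fix $j$. The numbers $y_j-H(\bX_{j,i})$ are nonnegative and have mean at most $D$. So the smallest is at most $D$, and the two smallest sum to at most $2D$. Let $X'$ be the variable giving the smallest, and let $X''$ be the sum of the other $\bX_{j,i}$. Then $\bY_j=X'+X''$, $y_j-H(X')\le D$ and $d[X';X'']\le D$.

By \cite{GGMT} there is a subspace $Q_j$ with $d[X';U_j]\le11D$, where $U_j$ is uniform on $Q_j$ and independent of everything else. Thus $H(X'+U_j)$ exceeds each of $H(X')$ and $H(U_j)$ by at most $22D$. Let $f$ be a binary vector, and let $A$ be independent of $X',X'',U_j$. By \eqref{eq:KV},
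\[
|H(A+f\otimes\bY_j)-H(A+f\otimes X')|\le D,\qquad |H(A+f\otimes X')-H(A+f\otimes U_j)|\le22D .
\]
For the second bound, compare both entropies with $H(A+f\otimes(X'+U_j))$. Replacing the $\bY_j$ by the $U_j$ one at a time, we conclude that for any binary vectors $f_j$ of equal length,
\begin{equation}\label{eq:replace}
H\Big(\sum_jf_j\otimes\bY_j\Big)=\dim\Big(\sum_jf_j\otimes Q_j\Big)+O(D).
\end{equation}

\underline{Step 3: the subspaces nearly form a solution.} Put $K=\sum_jg_j\otimes Q_j$ and $K_0=\bigoplus_bg_b\otimes Q_b\subseteq K$. By \eqref{eq:tight} and \eqref{eq:replace}, we have $\dim Q_j=a_j+O(D)$ and $\dim(K/K_0)=O(D)$.

For an arc $e=(b,b')$, the map $Q_e\to K/K_0$, $y\mapsto g_e\otimes y$, has kernel $Q_e\cap Q_b\cap Q_{b'}$. Since $|a_e-a_b|\le D$, it follows that
\begin{equation}\label{eq:arc}
\dim Q_b-\dim(Q_b\cap Q_{b'})=O(D).
\end{equation}
Next, apply to $K$ and $K_0$ the map that adds the coordinates in group $\beta$. By \eqref{eq:replace}, the image of $K$ has dimension $z_\beta+O(D)$. The image of $K_0$ is $\sum_{b\in\beta}Q_b$. Hence
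\[
\sum_{b\in\beta}\dim Q_b\ \ge\ \dim\sum_{b\in\beta}Q_b\ \ge\ n\kappa_\beta-O(D).
\]
Summed over $\beta$, the left sides are at most $n\kappa+\eta+O(D)$. So all three quantities agree to within $O(D+\eta)$, in every group.

\underline{Step 4: rounding.} By Step 3, there are subspaces $Q'_b\subseteq Q_b$ of codimension $O(D+\eta+1)$ that satisfy the group constraints exactly. Let $S_b$ be the intersection of the $Q'_{b'}$ over all nodes $b'$ reachable from $b$ along arcs, including $b$ itself. The $S_b$ form a solution. By \eqref{eq:arc}, $S_b$ has codimension $O(D+\eta+1)$ in $Q_b$. Therefore
\[
\sum_bc_ba_b\le nv+C_0(D+\eta+1)
\]
for a computable integer $C_0\geq0$ that does not depend on $\mu$. Take $\mu=C_0+2+\max_b|c_b|$. In \eqref{eq:obj} the total coefficient of $D$ is then negative, and the lemma follows with $C_1=\mu|\cB|+C_0$. \epf

\subsection{Converse}

Consider arbitrary encoders with vanishing error probability. Let $M$ denote all the messages, and let $M_X$ denote those of the sources $X_{j,i}$. Write $\bX$ for the blocks of these sources. Since $M$ is a function of $(M_X,\bT)$, Fano's inequality gives $H(\bZ|M_X,\bT)=o(n)$ and $H(\bT|M)=o(n)$. Therefore
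\begin{align*}
H(M)&\ge H(M_X,\bT)-o(n)\\
&=n(m-\kappa)-H(\bX|M_X,\bT)-o(n)\\
&\ge n(m-\kappa)-H(\bX|M_X,\bZ)-o(n)\\
&=n(m-\kappa)-\big[H(\bX|M_X)-H(\bZ|M_X)\big]-o(n).
\end{align*}
Given any value of $M_X$, the $\bX_{j,i}$ are still independent and the noise is unchanged. Apply Lemma~\ref{lem:oneshot} to each value and average. The average of $\eta$ is $H(\bZ|M_X,\bT)=o(n)$. Hence $H(M)\ge n(m-\mu|\cB|\kappa-v)-o(n)$, as required. \epf

\section{Proof of Lemma \ref{lem:matrix}}\label{app:matrix}

A \emph{term} is an expression formed from subspace variables by $+$ and $\cap$. Put $\dist(A,A')=\dim(A+A')-\dim(A\cap A')$. This is the least number of one-dimensional enlargements and reductions that take $A$ to $A'$. So $+$, $\cap$ and $\dim$ are $1$-Lipschitz in each argument. All constants below are computable from $\Phi$.

\underline{Step 1: from matrices to terms.} We use von Staudt's construction. The variables are subspaces $A_0,E_1,E_2,E_3,G_{12},G_{23}$ of $\F_2^n$, and one subspace $G(x)$ for each matrix variable $x$. Call a tuple \emph{admissible} if its span has dimension at most $\alpha n$ and $\dim A_0\le\theta n$. Call it \emph{standard} if the $E_i$ are the three coordinate subspaces of a copy of $(\F_2^d)^3$, and
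\[
G_{12}=\{(y,y,0)\},\qquad G_{23}=\{(0,y,y)\},\qquad G(x)=\{(y,0,xy)\},
\]
where $y$ ranges over $\F_2^d$. In a standard tuple, the graphs $G(f)=\{(y,0,fy)\}$ of all products are terms:
\begin{gather*}
G(0)=E_1,\qquad G(I)=(G_{12}+G_{23})\cap(E_1+E_3),\\
G(f'f)=\Big[\big((G(f)+G_{23})\cap(E_1+E_2)\big)+\big((G(f')+G_{12})\cap(E_2+E_3)\big)\Big]\cap(E_1+E_3).
\end{gather*}
Indeed, the two summands in the bracket are $\{(y,fy,0)\}$ and $\{(0,y,f'y)\}$. Identify $E_3$ with $\F_2^d$. Then $\im(f-f')=(G(f)+G(f'))\cap E_3$, and we take $J=A_0\cap E_3$. Thus $\Phi$ becomes an integer combination $\Psi$ of dimensions of terms. The supremum of $\Psi/n$ over admissible standard tuples is $v_\Phi(\alpha,\theta)$.

To remove the word ``standard'', define
\[
\Delta=\dim(E_1\cap E_2)+\dim((E_1+E_2)\cap E_3)+\sum_{(G,E,E')}\big[\dim(G\cap E')+\dist(G+E',E+E')\big].
\]
The sum runs over $(G_{12},E_1,E_2)$, $(G_{12},E_2,E_1)$, $(G_{23},E_2,E_3)$, $(G_{23},E_3,E_2)$ and all $(G(x),E_1,E_3)$. This is a nonnegative integer combination of dimensions of terms, and it vanishes on standard tuples.

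Every admissible tuple is within distance $O(\Delta)$ of an admissible standard tuple. To see this, note that $\dim G=\dim E+O(\Delta)$ for each triple. So the dimensions of the $E_i$ agree to within $O(\Delta)$. Shrink the $E_i$ by $O(\Delta)$ so that they are independent and of equal dimension. Now consider $(G_{12},E_1,E_2)$, $(G_{23},E_2,E_3)$ and each $(G(x),E_1,E_3)$. Intersect $G$ with $E\oplus E'$, and in the result take a complement of $G\cap E'$. This is the graph of a linear map into $E'$, defined on a subspace of $E$ of codimension $O(\Delta)$. Extend the map to $E$. For $G_{12}$ and $G_{23}$ the map has a kernel of dimension $O(\Delta)$, so a change of rank $O(\Delta)$ makes it an isomorphism. These two isomorphisms identify the $E_i$, and the tuple is now standard. Its span has not grown and $A_0$ has not changed, so it is admissible.

Since $\Psi$ is Lipschitz, there is an integer $C$ such that $\Psi'=\Psi-C\Delta$ satisfies $\sup\Psi'/n=v_\Phi(\alpha,\theta)$, with the supremum taken over all admissible tuples.

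\underline{Step 2: from terms to a program.} Create a node $t$ for each variable and each subterm occurring in $\Psi'$. Create one more node $o$, with an arc to it from each of these. Each of these nodes forms a group by itself, and the group of $A_0$ is the distinguished one. For each subterm $t=t_1+t_2$ or $t=t_1\cap t_2$, create a group $\{t',t''\}$ with arcs $(t',t_1)$ and $(t'',t_2)$. Then proceed as follows.
\begin{itemize}
\item If $t=t_1+t_2$, add the arcs $(t_1,t)$ and $(t_2,t)$. Put
\[
\delta_t=\dim S_t-\dim S_{t'}-\dim S_{t''}.
\]
\item If $t=t_1\cap t_2$, add the arcs $(t,t_1)$ and $(t,t_2)$. Put
\[
\delta_t=\dim S_{t_1}+\dim S_{t_2}-\dim S_t-\dim S_{t'}-\dim S_{t''}.
\]
\end{itemize}
In any solution, $\dim S_{t'}+\dim S_{t''}\le\dim(S_{t_1}+S_{t_2})$. So $\delta_t$ is at least the distance from $S_t$ to $S_{t_1}+S_{t_2}$ or to $S_{t_1}\cap S_{t_2}$, respectively. The subspaces at the variable nodes form an admissible tuple. By induction on terms, each $S_t$ is within $O(\sum_u\delta_u)$ of the value of $t$ on that tuple.

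Conversely, every admissible tuple gives a solution with all $\delta_t=0$. Let $S_o$ be its span and let $S_t$ be the value of $t$. Put $S_{t'}=S_{t_1}$, and let $S_{t''}$ be a complement of $S_{t_1}\cap S_{t_2}$ in $S_{t_2}$.

As the objective, take $\Psi'$ with each $\dim t$ replaced by $\dim S_t$, minus $C'\sum_t\delta_t$. For a sufficiently large computable integer $C'$, the value of the program is $\sup\Psi'/n=v_\Phi(\alpha,\theta)$. Finally, add the slack nodes. \epf

\section{Proof of Lemma \ref{lem:tri}}\label{app:tri}

Regard $M=\F_2^d$ as a module over the polynomial ring $\F_2[x]$. Put $m_j=\dim(x^jM/x^{j+1}M)$, so that $m_0=a$. Let $N$ be the submodule generated by $\im(xux-ux^2)$ and a linear complement of $\im x+\im ux$. It has at most $g$ generators. Write $\bar M=M/N$.

The matrix $u$ induces a map $\bar u:xM\to\bar M$ that commutes with $x$, and $\bar M=x\bar M+\bar u(xM)$. Multiplying by $x^j$ and by $x^{j+1}$ gives
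\[
x^j\bar M=x^{j+1}\bar M+\bar u(x^{j+1}M),\qquad \bar u(x^{j+2}M)\subseteq x^{j+1}\bar M .
\]
Hence $\dim(x^j\bar M/x^{j+1}\bar M)\le m_{j+1}$.

The natural surjection $x^jM/x^{j+1}M\to x^j\bar M/x^{j+1}\bar M$ has a kernel that is a quotient of $N\cap x^jM$ and is annihilated by $x$. Since $\F_2[x]$ is a principal ideal domain, the submodule $N\cap x^jM$ of $N$ also has at most $g$ generators. So the kernel has dimension at most $g$. It follows that $m_j\le m_{j+1}+g$ for all $j$, and therefore
\[
d\ge\sum_{j=0}^{t-1}m_j\ge\sum_{j=0}^{t-1}(a-jg)=ta-\binom t2g .
\]

For the examples, let $M=\F_2[x,y]/(x,y)^k$, which has dimension $\binom{k+1}2$. Multiplication by $x$ and multiplication by $y$ have the same kernel, spanned by the $k$ monomials of degree $k-1$. So $a=k$, and there is a linear map $u$ with $ux=y$. Then $xux=xy=yx=ux^2$, and $\im x+\im ux=(x,y)M$ has codimension one. Thus $g=1$. \epf

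\end{document}
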